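\documentclass[12pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,hyperref}
\usepackage[inline]{enumitem}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newcommand{\Z}{\mathbb{Z}}\newcommand{\R}{\mathbb{R}}\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}\newcommand{\E}{\mathbb{E}}\newcommand{\f}{\mathbf{f}}
\DeclareMathOperator{\poly}{poly}
\numberwithin{equation}{section}

\begin{document}
\title{Singly exponential bounds in Rado's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that if a system of $n$ linear equations satisfies the columns condition modulo a prime $p>\exp((2r)^{O_n(1)})$, then every $r$-colouring of the non-zero residues contains a monochromatic solution. This confirms a suggestion of Sanders, and gives a singly exponential bound for the Rado numbers of every partition regular system.
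\end{abstract}
\maketitle

\section{Introduction}

A matrix $A$ satisfies the columns condition over a field if its columns can be split into an ordered list of blocks so that the sum of each block lies in the span of the columns in earlier blocks. Rado \cite{Rad} showed that if an integer matrix satisfies this condition over $\Q$ then there is a largest $N$, written $\mathfrak R_A(r)$, for which $\{1,\dots,N\}$ has an $r$-colouring with no monochromatic solution to $Ax=0$. For $x+y=z$ this is the Schur number, which is $\exp(O(r\log 2r))$ by Schur's argument \cite{Schur}.

Sanders \cite{San2} considered the same problem modulo a prime, where he found a bound depending only on $r$ and the number $n$ of equations. He proved that for $n=1$ it may be taken singly exponential in a power of $r$, and suggested that this might be so for all $n$. We prove that it is.

\begin{theorem}\label{thm.mod}
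Let $p$ be prime and let $A$ be a matrix with $n$ rows satisfying the columns condition over $\Z/p\Z$. If some $r$-colouring of $(\Z/p\Z)^*$ has no monochromatic solution to $Ax=0$, then $p\leq \exp((2r)^{O_n(1)})$.
\end{theorem}

The integer version follows quickly.

\begin{theorem}\label{thm.int}
If $A$ is an integer matrix with $n$ rows satisfying the columns condition over $\Q$, then $\mathfrak R_A(r)\leq\exp(O_A(r^{O_n(1)}))$.
\end{theorem}

Unless $Ax=0$ has a non-zero constant solution, $\mathfrak R_A(r)$ grows at least exponentially \cite[Theorem 5]{FK}, so the bound has the right shape. We have not tried to optimise the exponent.

For one equation, Theorem \ref{thm.int} is due to Cwalina and Schoen \cite{CS}, and Sanders \cite{San1} has the exponent $2+o(1)$. For Brauer configurations, meaning progressions together with their common difference, Chapman and Prendiville \cite{CP} gave a doubly exponential bound, and Prendiville \cite{Pre} a singly exponential one for four points in a finite field model. For Folkman's finite sums theorem Taylor \cite{Tay} gave a tower-type bound. The standard proofs for general systems iterate the van der Waerden or Hales--Jewett theorem.

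The difficulty is that the colours must be dealt with in turn. A colour may be very sparse until earlier colours have been controlled by passing to a progression, and each such passage replaces the length by a small power of it. Our main tool, Theorem \ref{thm.it}, says that these losses can be made to add rather than multiply.

The same difficulty is overcome, for progression-free sets, in OpenAI's quasipolynomial bound for Szemer\'edi's theorem \cite{OAI}. That bound does not appear to imply ours, because of the sparse colours, and we use no result from \cite{OAI}. We do take from it the patches and slots of \S\ref{sec.patch}, the idea of sampling windows inside a polynomial cell and returning what is found there to the ambient box, and the two-radius certificates of \S\ref{sec.it}. What is different here is an induction on the degree, in which the top degree structure is recorded as a property of short windows. Only one degree is then in play at any time. The one deep input is the inverse theorem of Leng, Sah and Sawhney \cite{LSS}.

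In \S\ref{sec.main} we deduce both theorems from Proposition \ref{prop.reg}. We prove that in \S\ref{sec.reg}, after developing the tools in \S\S\ref{sec.patch}--\ref{sec.it}.

\subsection*{Notation}
We write $e(x)=\exp(2\pi ix)$, $\T=\R/\Z$ and $W_N=\{-N,\dots,N\}^D$. For $K\geq2$, $\poly(K)$ is a power of $K$ whose exponent depends only on the degrees involved; in a hypothesis it is a sufficiently large such power. A quantity is \textbf{$K$-bounded} if it is at most $\exp(\poly(K))$, and \textbf{$K$-large} if it is at least $\exp(-\poly(K))$. A \textbf{cube} is a tuple $(x+\omega\cdot h)_{\omega\in\{0,1\}^j}$, and the Gowers norm $U^j$ on a box is defined by averaging over the cubes in it.

We often use the following consequence of Cramer's rule.
\begin{itemize}
\item[(L)] In a sequence of $K$-bounded vectors in $\Z^k$, $k\leq K$, only $\poly(K)$ terms enlarge the group generated by their predecessors. Every term is a $K$-bounded combination of these. A point of $\T^k$ at which they are all within $\eta$ of $0$ is within $\eta\exp(\poly(K))$ of their annihilator.
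\end{itemize}

\section{Proofs of Theorems \ref{thm.mod} \& \ref{thm.int}}\label{sec.main}

Throughout, $G=\Z/p\Z$. For $u\in G^D$ and $n\in(\Z^D)^t$ we write $nu\in G^t$ for the matrix product. Given $k,u,N,\kappa$, define a seminorm on functions $g:G^t\to\R$ by
\[
\|g\|^{2^k}=\E\prod_{\omega\in\{0,1\}^k}g(x+x_1^{\omega_1}+\dots+x_k^{\omega_k}).
\]
Here $x$ is the image under $n\mapsto nu$ of a uniform element of $W_N^t$, and the $x_i^0,x_i^1$ are independent images of uniform elements of $W_{N/\kappa}^t$.

\begin{proposition}\label{prop.reg}
Suppose that $k\geq2$, that $t,J,\epsilon^{-1}\leq K\in\mathbb N$, and $\kappa=2^K$. Let $G^t$ act on a set $\mathcal X$, and let $P_0\in\mathcal X$, $f:\mathcal X\to[0,1]$ and $\Phi_1,\dots,\Phi_J:\mathcal X\times G^t\to\mathcal X$. If $p\geq\exp(\poly(K))$ then there are $D=O_k(t)$, $u\in G^D$ with $u_1\neq0$, $N\geq\kappa^2$ and $P\in\mathcal X$ with the following properties. The point $P$ is reached from $P_0$ by translations and at most $5/\epsilon$ maps $\Phi_j(\cdot,z)$. With $z$ distributed like $x$ above and $\beta:=\E f(P+z)$,
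\[
\mathbb P_z\big(\|f(\Phi_j(P,z)+\cdot)\|>\beta+\epsilon\big)\leq\epsilon\quad\text{for all }j.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm.mod}]
Constants may depend on $n$. We suppose $p$ is large and find a solution.

We begin with Deuber's parametrisation \cite{Deu}, as in \cite[\S2]{San2}. Merging any block that does not enlarge the span with its successor, we may assume there are $d\leq n+1$ blocks. Each block sum is a combination of at most $n$ earlier columns. Hence there is $F\subset G$ of size $O(1)$, containing $0$ and $1$, such that for each $a\in G^d$ some solution of $Ax=0$ has all its entries of the form $a_i+\sum_{i'>i}f_{i'}a_{i'}$ with $f_{i'}\in F$. Let $\mathcal L_l$ be the set of such forms in $a_1,\dots,a_l$. For a colour class $C$ let
\[
X_{C,l}=\{a\in G^l:\ell(a)\in C\text{ for all }\ell\in\mathcal L_l\}.
\]
It is enough to show that some $X_{C,d}$ is non-empty.

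Choose $c\in G^d$ at which none of the forms vanishes, and write $c$ also for its truncations. Let $F'=\{f/\ell(c):f\in F,\ \ell\in\bigcup\mathcal L_l\}$ and $k=|F'|$. Then
\begin{equation}\label{eq.ext}
y\in C\text{ and }a+\mu yc\in X_{C,l}\text{ for all }\mu\in F'\quad\Longrightarrow\quad(a,y)\in X_{C,l+1}.
\end{equation}

As in \cite{San2}, the coefficients are harmless because they generate a semigroup of polynomial growth. Let $E$ be a list of $O(1)$ elements consisting of $1$, $\kappa$, the $c_i$, and all $\mu$, $1/(\mu-\mu')$ and $\mu'/(\mu-\mu')$ with $\mu\neq\mu'$ in $F'$. Let $E_b$ be the set of formal monomials of degree at most $b$ in this list, and put $\Sigma_bz=\sum_{\lambda\in E_b}\lambda z_\lambda$.

Take $\epsilon=(2r)^{-C_1}$ with $C_1$ large, and $b_0=\lceil30/\epsilon\rceil$. Let $\mathcal X$ consist of the pairs $(b,(P_{C,l}))$ with $b\leq b_0$ and $P_{C,l}\in G^l$. Index the coordinates of $G^t$ by triples $(C,l,\lambda)$ with $\lambda\in E_{b_0}$, and let $z$ act by $P_{C,l}\mapsto P_{C,l}+(\Sigma_bz_{C,l})c$. Let $f$ be the average over $(C,l)$ of $1_{X_{C,l}}(P_{C,l})$.

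The map $\Phi_0$ acts by $z$ and then lowers $b$ by $4$. For $0\leq l<d$ the map $\Phi_{C,l}$ does the same, except that it replaces the $(C,l+1)$ entry by
\[
(P_{C,l}+(\Sigma_bz_{C,l})c,\ \Sigma_{b-2}z_{C,l+1}).
\]
Apply Proposition \ref{prop.reg} from a point with $b=b_0$, with $K=(2r)^{O(1)}$ large. We get $P=(b,(P_{C,l}))$ with $b\geq4$.

Let $\nu_{b'}$ be the law of $\Sigma_{b'}z_{C,l}$. If $y$ is in the support of $\nu_{b'-2}$ and $\lambda\in E$, then translation by $\pm\lambda y$ changes $\nu_{b'}$ by $O(tD/\kappa)\leq\epsilon$ in total variation. Indeed, each term $\lambda'z$ of $\lambda y$ is absorbed by the coordinates indexed by $\lambda'$ and $\kappa\lambda'$. Put $g_{C,l}(x)=1_{X_{C,l}}(P_{C,l}+xc)$ and $\beta_{C,l}=\int g_{C,l}\,d\nu_b$. The average of the $\beta_{C,l}$ is $\beta$.

Next we use the uniform convexity of box norms (cf.\ \cite{Hat}). Let $\|\cdot\|_*^{2^k}=\E_z\|\cdot\|^{2^k}$. Take signs $\sigma_\omega$, uniform subject to having product $1$, and apply the Gowers--Cauchy--Schwarz inequality to the functions $g+\sigma_\omega g'$. This gives
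\[
\|g\|_*^{2^k}+\|g'\|_*^{2^k}\leq\tfrac12\big(\|g+g'\|_*^{2^k}+\|g-g'\|_*^{2^k}\big).
\]
The function $h=f(\Phi_0(P,z)+\cdot)$ has mean $\beta+O(\epsilon)$ and $\|h\|_*^{2^k}\leq\beta^{2^k}+O(\epsilon)$. Taking $g,g'=(h\pm\beta)/2$ we get $\|h-\beta\|_*^{2^k}=O(\epsilon)$. Averaging out the coordinates of all entries but one does not increase the seminorm. Thus
\[
\E\prod_\omega(g_{C,l}-\beta_{C,l})(x+x_1^{\omega_1}+\dots+x_k^{\omega_k})=O(r^{2^k}\epsilon),
\]
where now $x\sim\nu_b$ and the $x_i^0,x_i^1$ are independent and identically distributed in the support of $\nu_{b-4}$.

Let $y\sim\nu_{b-2}$. Since $u_1\neq0$, some colour has $\mathbb P(y\in C)\geq1/2r$. Fix $\mu\in F'$. The law of $(x,y)$ is almost invariant under adding $(x_i,0)$, and under adding $(-\mu'x_i,x_i)/(\mu-\mu')$ for $\mu'\neq\mu$. Each of these $k$ shifts adds $x_i$ to $x+\mu y$, while fixing $y$ or $x+\mu'y$. So $k$ applications of Cauchy--Schwarz for each $\mu$ give
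\[
\E\,1_C(y)\prod_{\mu\in F'}g_{C,l}(x+\mu y)\geq\beta_{C,l}^k/2r-O(r\epsilon^{1/2^k}).
\]
By (\ref{eq.ext}) and almost invariance, the same bound holds for the mean of the $(C,l+1)$ term of $f(\Phi_{C,l}(P,z)+\cdot)$. The other terms keep their means up to $O(\epsilon)$, and the whole has mean at most $\beta+O(\epsilon)$. Hence
\[
\beta_{C,l+1}\geq\beta_{C,l}^k/2r-O(r\epsilon^{1/2^k}),
\]
with $\beta_{C,0}=1$. For $C_1$ large this gives $\beta_{C,d}>0$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.int}]
We may assume some row of $A$ has sum $\sigma\neq0$. Let $H=\sum|a_{ij}|$. Take a solution-free $r$-colouring of $\{1,\dots,N\}$ with $N$ large, and a prime $N/2<p\leq N$. Then $A$ satisfies the columns condition modulo $p$.

For $x\neq0$ let $y$ be the least residue of $\sigma x$. If $|y|<p/2H$, colour $x$ by the sign of $y$ and the colour of $|y|$. A monochromatic solution of this kind would lift to $\Z$. Colour the remaining $x$ by the interval of length at most $p/4H^2$ containing them, from a fixed partition. On such a class the chosen row takes values within $p/4H$ of $\sigma x_1$, so it does not vanish. Now apply Theorem \ref{thm.mod} with $2r+O_A(1)$ colours.
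\end{proof}

\section{Patches}\label{sec.patch}

Fix a Lipschitz function $\psi:\R\to[0,1]$, equal to $1$ on $[-\frac12,\frac12]$ and supported in $[-1,1]$, with $|\widehat\psi(\xi)|\ll\exp(-|\xi|^{1/2})$. On vectors it denotes the product over coordinates.

A \textbf{slice} of a box $Q\subset\Z^d$ is a subset which is a product of progressions with a common difference, its modulus. A \textbf{system} of degree $j$ is a list of integer variables $b_i$, called \textbf{slots}, with weights $1\leq w_i\leq j$, together with real polynomials $A_i(n,b)$. Giving $n$ weight $1$, we ask that $A_i$ have weight at most $w_i$ and involve only slots of weight less than $w_i$. The \textbf{residuals} are $y_i=A_i-b_i$. A \textbf{patch} is a function
\[
\Psi(n)=1_S(n)\sum_b\prod_i\psi(y_i(n,b)/\rho_i),
\]
with $S$ a slice and widths $\rho_i\leq\frac14$. At most one $b$ contributes. The patch has complexity at most $K$ if $d$, the number of slots, and the logarithms of the modulus and of each $1/\rho_i$ are at most $K$. Products of patches are patches, and patches of degree $0$ are slices.

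A \textbf{phase} of degree $j$ is a real polynomial $P(n,b)$ of weight at most $j$ on a system of degree $j-1$. Suppose that $\Psi$ is a patch of degree $j-1$ whose system contains that of $P$, up to adding bounded constants to the $A_i$. Then $\Psi e(P)$ is a \textbf{character} of degree $j$. We say $P$ is \textbf{$K$-trivial} on $Q$ if some such character of complexity $K$ has $|\E_Q\Psi e(P)|\geq e^{-K}$. We write $P\sim P'$ if $P-P'$ is $\poly(K)$-trivial.

A \textbf{factor} consists of a system, a width, and a partition of $Q$ into slices. Its patches are formed by adding constants from $[-\frac12,\frac12]$ to the $A_i$ and choosing a slice. If these choices are uniformly random then $\E\Psi(n)$ does not depend on $n$, so a factor serves as a partition of unity. It \textbf{determines} a function, or a phase modulo $1$, to accuracy $\epsilon$ if, after discarding a proportion $\epsilon$ of $Q$, the function varies by at most $\epsilon$ on the support of each patch. All our factors have complexity $\poly(K,\log1/\epsilon)$ and at most exponentially many slices in that quantity.

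\begin{lemma}[Inverse theorem]\label{lem.lss}
Suppose that $j\geq1$, that $|f|\leq1$ on a box of dimension at most $K$, and that $\|f\|_{U^{j+1}}\geq e^{-K}$. Then $f$ has $K$-large correlation with a patch, and with a character, of degree $j$ and complexity $\poly(K)$.
\end{lemma}
\begin{proof}
Embed the box by a Freiman isomorphism as a $K$-large subset of an interval. By \cite[Theorem 1.2]{LSS}, $f$ has $K$-large correlation with a nilsequence $F(g(n)\Gamma)$ of degree $j$ and dimension $\poly(K)$, whose complexity and Lipschitz norm are $K$-bounded. If $\gamma\in\Gamma$ has Mal'cev coordinates $-b$, then the coordinates of $g(n)\gamma$ are the residuals of a system weighted by the filtration. A partition of unity in these coordinates gives $F(g(n)\Gamma)=\sum_b\widetilde F(y(n,b))$, where $\widetilde F$ has bounded support and $K$-bounded Lipschitz norm. Convolving $\widetilde F$ with a narrow bump gives patches. Fourier expansion in the slots of weight $j$ gives characters.
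\end{proof}

\begin{lemma}[Expansion]\label{lem.exp}
Take a system of degree $j$ on $\Z^d$ and maps $\Lambda_k:\Z^{d'}\to\Z^d$, each linear or constant, with all dimensions and counts at most $K$. There is a system of degree $j$ on $\Z^{d'}$, with $\poly(K)$ slots $b'$ and residuals $y'$, such that
\[
y_i\Big(\sum_kl_k\Lambda_k(x),\beta\Big)=Y_i(y',l,c)-c_i\quad\text{identically.}
\]
Here $\beta_i-c_i$ is an integer polynomial in $b',l,c$, and $Y_i$ is affine in $y'$ with $K$-bounded coefficients. Both have weight at most $w_i$ in $(l,c)$, where $l$ has weight $1$ and $c_k$ has weight $w_k$, and both involve only those $c_k$ with $w_k<w_i$.

Given a phase $P$ of degree $j+1$ on the system, we may also arrange that
\[
P\Big(\sum_kl_k\Lambda_k(x),\beta\Big)\equiv\sum_\nu P_\nu(x,b')l^\nu+Y(y',l,c)\pmod1.
\]
Here $Y$ is of the same kind, and $l^\nu$ runs over the monomials of degree $j+1$ in those $l_k$ for which $\Lambda_k$ is linear.
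\end{lemma}
\begin{proof}
Proceed in order of weight. Expand $A_i(\sum l_k\Lambda_k(x),\beta)$ in monomials in $(l,c)$. By induction, the coefficient $A'$ of a monomial has weight at most its degree $w$ in the $l_k$ with $\Lambda_k$ linear. If $w=0$, split $A'$ into integer and fractional parts. Otherwise introduce a slot of weight $w$ and write $A'=b'+y'$. Integer terms go into $\beta_i$ and the rest into $Y_i$.

If $A'$ contains a term $\alpha b'_k$ of weight $w$, we first rewrite that term as $\lfloor\alpha\rfloor b'_k+\{\alpha\}A'_k-\{\alpha\}y'_k$ and keep only the middle part in $A'$. Treat $P$ in the same way, leaving the coefficients with $w=j+1$ alone.
\end{proof}

When $l$ is $K$-bounded, bounded residuals correspond to $K$-bounded $c$. So approximate values of $y'$ determine the residuals at exponentially many points at once. We combine this with the sampling device of Bogdanov--Viola and Kaufman--Lovett \cite{BV,KL}. Identify $Q$ with a product of cyclic groups, with addition $\oplus$. For $|g|\leq1$ and uniform $n,h_1,\dots,h_J$, pairwise independence gives
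\begin{equation}\label{eq.samp}
\E\big|\E_{l\in\{0,1\}^J}\,g(n\oplus l\cdot h)-\E_Qg\big|^2\leq2^{-J}.
\end{equation}
For fixed $h$, the vectors $(n\oplus l\cdot h)-n$ are combinations of the $h_k$ and the sides of $Q$. Their coefficients are determined by the rough position of $n$, away from a small boundary set. Thus Lemma \ref{lem.exp} applies, and if $g$ is a patch then one factor determines all the $g(n\oplus l\cdot h)$.

A \textbf{substitution} is a map $(\Z^d)^a\to(\Z^d)^{a'}$ given by an integer $a'\times a$ matrix. We call the factors $\Z^d$ \textbf{blocks}.

\begin{lemma}\label{lem.triv}
Consider phases and characters of degree $j\geq1$ and complexity at most $K$.
\begin{enumerate}[label=(\roman*)]
\item If $\chi$ is a character then $\chi(n+h)\overline{\chi(n+h')}$ is, to within $e^{-K}$, a combination of patches of degree $j-1$ with $K$-bounded total coefficient. If $|f|\leq1$ and $|\E f\chi|\geq e^{-K}$, then $\|f\|_{U^{j+1}}$ is $K$-large.
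\item A $K$-trivial phase is determined to accuracy $e^{-K}$ by a factor of degree $j-1$.
\item The relation $\sim$ is preserved by rational combinations of $\poly(K)$ phases with $K$-bounded heights. It is also preserved by $K$-bounded integer affine maps between boxes whose sides have $K$-bounded ratios.
\item Let $M_k$ be $\poly(K)$ many $K$-bounded substitutions and let $\lambda_k$ be $K$-bounded integers with $\sum\lambda_kM_k^{\otimes j}=0$. Then $\sum\lambda_kP(M_kx+h_k)\sim0$ for all $h_k$, and for any bounded changes of constants in the copies of the system.
\item If a $j$-linear form is $K$-trivial on $([-N,N]^d)^j$, then for some $K$-bounded $q$ each coefficient $\alpha$ has $\|q\alpha\|_\T\leq\exp(\poly(K))N^{-j}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Apply Lemma \ref{lem.exp} with the identity as the only linear map. The term $P_\nu$ cancels, and on a slice what remains is a Lipschitz function of $y'$. The second claim follows by Cauchy--Schwarz and induction on $j$, the case $j=1$ being Fourier analysis.

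(ii) Apply (\ref{eq.samp}) to the biased character $\chi$ with $J=\poly(K)$. For some $h$ and almost all $n$, the number $e(-P(n))\E\chi$ is close to the average of $e(-P(n))\chi(n\oplus l\cdot h)$. Again $P_\nu$ cancels, so these terms are determined by $y$, $y'$ and a partition into slices.

(iv) In Lemma \ref{lem.exp} take the entries of the matrix, and the coefficients of the $h_k$, as the variables $l$. The hypothesis says that every $P_\nu$ cancels. So the sum is determined by a factor of degree $j-1$, and is therefore biased on one of its patches. The same argument shows that $P(Mx+h)\sim P(Mx)$ for any linear $M$.

(iii) Integer combinations are covered by (ii). For an affine map, compose with a random translation so that a small sub-box mostly avoids the discarded set, pull back the factor, and remove the translation as in (iv). Finally, if $qP\sim0$ then $P(qx)\sim q^jP(x)\sim0$. So $P$ is biased on a patch of modulus divisible by $q$.

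(v) By (iii), $\alpha n^j\sim0$ on $[-N,N]$. By (i), $e(\alpha n^j)$ then has $K$-large $U^j$ norm, or is biased on a slice if $j=1$. The claim is now Weyl's inequality.
\end{proof}

\begin{lemma}[Flattening]\label{lem.flat}
Let $\Psi$ be a patch of degree $j$ and complexity at most $K$ on a translate $H$ of $([-N,N]^d)^a$. Let $g$ be real with $|g|\leq1$ and $\E\Psi g\geq4\gamma\geq e^{-K}$. Suppose that $D\leq K$, $L\leq e^K$ and $N\geq\exp(\poly(K))$. Let $n$ range over $W_L$ in some chosen blocks and vanish in the others.

Then there is a patch $\Psi^*$ on $H\times([-N,N]^d)^D$ of degree $j$, complexity $\poly(K)$ and $K$-large mean, such that a $\Psi^*$-proportion at least $\gamma$ of pairs $(x,v)$ have the following properties.
\begin{enumerate}[label=(\roman*)]
\item The points $x+nv$ lie in the support of $\Psi$, and $\E_ng(x+nv)\geq\gamma$.
\item Each slot $b_i$ is an integer polynomial in $n$ of degree at most $w_i$, and the non-constant coefficients of the residuals are at most $e^{-K}$.
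\end{enumerate}
\end{lemma}
\begin{proof}
Schmidt's theorem \cite{Sch} (see also \cite[\S2]{LSS2}) says that for reals $\alpha_1,\dots,\alpha_m$ there is $1\leq q\leq X$ with $\max\|q^i\alpha_k\|_\T\ll_imX^{-c_i/m^2}$. Consider a system on $W_{L'}^a$. For each weight in increasing order, and each degree in decreasing order, apply this to the leading coefficients and cut into short slices of modulus $q$. After $O(1)$ rounds, for a suitable $K$-bounded $L'$, almost all of $W_{L'}^a$ is tiled by sets $l_0+qW_L^a$. On each tile the slots can be taken to be integer polynomials with almost constant residuals. The errors can be made smaller than any prescribed $K$-large quantity. The same holds with only the chosen blocks moving.

Take $x_0$ uniform in $H$. Take $u_1,\dots,u_D$ uniform among very short vectors, of $K$-large relative length, that are divisible by the modulus of $\Psi$. By Lemma \ref{lem.exp} the system restricted to $l\mapsto x_0+lu$ has coefficients that are affine in the residuals $y'$ of a system in $(x_0,u)$. So on each patch of a fine enough factor a single tiling works, and $\Psi$ is almost constant on each tile.

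Choose the patch and the tile at random. The point $x_0+(l_0+qn)u$ is almost uniform. Hence for some choice the mean of $\Psi g$ is at least $3\gamma$, on a patch of $K$-large mean. Change variables to $(x,v)=(x_0+l_0u,qu)$. The shear has negligible effect on $H$ because $u$ is short.
\end{proof}

It will matter that the proportion $\gamma$ does not depend on $L$.

\section{Returning from windows}\label{sec.ret}

Fix $s\geq1$. For an $s$-linear map $B$ into $\R^m$ and $w=(w_1,\dots,w_k)$, let $\Theta_B(w)=\Theta(w)$ be the array $(B(w_{i_1},\dots,w_{i_s}))_{I\in[k]^s}$. Thus $\Theta(Mw)=M^{\otimes s}\Theta(w)$. The \textbf{components} of a phase $P$ of degree $s$ on $k$ blocks are
\[
P_I(z_1,\dots,z_s)=\frac1{s!}\sum_{\omega\in\{0,1\}^s}(-1)^{s-|\omega|}P\Big(\sum_l\omega_l\iota_{i_l}z_l\Big),
\]
where $\iota_i$ includes the $i$th block. For an ordinary polynomial these are multilinear, and its part of degree $s$ is $\sum_IP_I(w_{i_1},\dots,w_{i_s})$.

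Let $B$ be defined on a lattice containing $\Z^d$, and let $\widetilde B=(B^\sigma)_{\sigma\in S_s}$ list the results of permuting its arguments. We say $B$ is \textbf{$(\rho,R,M_0)$-regular} at scale $N$ if there is an $S_s$-invariant subspace $V$ containing all values of $\widetilde B$ such that
\begin{itemize}
\item $V$ is cut out by integer vectors of $\ell^1$ norm at most $1/R\rho$;
\item if $\xi\notin V^\perp$ is integral and $|\xi|_1\leq R/\rho$, then $\xi\cdot\widetilde B$ is not $M_0$-trivial on $([-N,N]^d)^s$.
\end{itemize}
Let $V_k$ be the space of arrays $y$ with $(y_{\sigma I})_\sigma\in V$ for all $I\in[k]^s$. Then $\Theta(w)\in V_k$, and these spaces are respected by every $M^{\otimes s}$. By the first condition, an element of $V_k+\Z^{mk^s}$ of size $o(R\rho)$ lies in $V_k$.

A \textbf{frame} is a tuple $\f=(x_1,\dots,x_t,v_1,\dots,v_D)$ with $x_i\in o_i+\Z^d$ and $v_l\in\Z^d$. We choose it with probability proportional to
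\begin{equation}\label{eq.frame}
\psi\big((\f-(o,0))/N\big)\,\psi\big((\Theta(\f)-c)/\tau\big).
\end{equation}
Here $\Theta(\f)-c$ is reduced modulo $1$, and $c\in V_{t+D}$ vanishes at indices involving some $v_l$. Given an $a\times t$ integer matrix $\Lambda$, for $n\in Q=W_L^a$ put
\[
w_\f(n)=\Lambda x+nv\qquad\text{and}\qquad z_\f(n)=(n,w_\f(n)).
\]
Then $w_\f(n)$ lies in the box $H$ with centre $\Lambda o$ and half-side $2KLN$. Put $\rho_1=\tau(2KL)^s$. Our standing assumptions are
\begin{gather*}
a,t,d,m,D\leq K\leq K_1\leq K_2,\qquad D\geq(s+2)D_0\text{ where }D_0=30(s+2)a,\\
\max(|\Lambda|_\infty,\exp(\poly(K)))\leq L\leq e^{K_1},\qquad\rho_1\leq\rho\leq\min(e^{K_1}\tau,\tfrac18),\\
R\geq\max(\exp(\poly(K_1)),\poly(K_2)),\qquad R/\rho\leq e^{K_2},\qquad M_0,\log N\geq\poly(K_2),
\end{gather*}
and that $B$ is $(\rho,R,M_0)$-regular at scale $N$. A quantity is \textbf{negligible} if it is at most $\exp(-K_2^C)$ for as large a constant $C$ as we need. When $m=0$ there is no $B$, and the conditions on $\rho,\tau,R,M_0,N$ reduce to $N\geq\exp(\poly(K,\log L))$.

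Let $H^*$ be the set of $w\in H$ for which $\Theta(w)=\Lambda^{\otimes s}c+b+y$ with $b$ integral and $|y|_\infty\leq2\rho_1$. A \textbf{$q$-cell} of mesh $\eta$ is obtained from $H^*$ by fixing $w$ and $b$ modulo $q$, and confining $(w/LN,y/\rho_1)$ to a box of a grid of side $\eta$. It is a slice intersected with the condition that $\Theta/q$ lie in a box modulo $1$.

We shift grids at random, so that points are unlikely to lie near faces. A cell is \textbf{proper} if $q$ is $K$-bounded and it contains a point whose distance from the faces is $K$-large. For $m=0$ a proper cell is a slice of $K$-large density.

\begin{proposition}[Return]\label{prop.ret}
Let $f:Q\times H\to[0,1]$ and $0\leq\alpha\leq1$. Let $\phi^\pm:\T^k\to[0,1]$ be $e^K$-Lipschitz, where $0\leq k\leq K$. Suppose that with probability at least $e^{-K}$ there are a patch $\Psi_\f$ on $Q$ of degree $s-1$ and complexity $K$, and a $k$-tuple $P_\f$ of phases of degree $s$ on its system, with
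\[
\E_n\Psi_\f(n)\big(f(z_\f(n))\phi^-(P_\f(n))-\alpha\phi^+(P_\f(n))\big)\geq e^{-K}.
\]
Then there are $n\in Q$, a proper cell $C$, a patch $\Psi$ on $H$ of degree $s-1$ and complexity $\poly(K)$, and a $k$-tuple $P$ of phases on its system, such that
\[
\E_{w\in C}\Psi(w)\big(f(n,w)\phi^-(P(w))-(1-K^{-1})\alpha\phi^+(P(w))\big)\text{ is $K$-large.}
\]
Suppose also that each $P_\f$ is an ordinary polynomial with degree $s$ part $X\Theta_{B_\f}$, where $X$ is a fixed $0$--$1$ matrix and $B_\f$ has $m'\leq K$ coordinates. Then we may arrange that on the sets $x+W_{L'}^av$ given by Lemma \ref{lem.flat} for $\Psi$, the degree $s$ part of $P$ is $X\Theta_{B'}$ for some $B'$ with $m'$ coordinates.
\end{proposition}

The point is that the bounds depend on neither $L$ nor $\rho$. We prove the proposition at the end of the section.

\begin{lemma}[Equidistribution]\label{lem.eq}
Let $k\leq\poly(K)$ and $q\leq R$. Let $\xi\notin V_k^\perp$ be integral with $|\xi|_1\leq R^{3/4}/\rho$. Then $\xi\cdot\Theta/q$ is not $\poly(K_2)$-trivial on any box whose sides have $K_2$-bounded ratio to $N$.

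Consequently, condition $\Theta$ to lie modulo $1$ in a ball of radius between $\tau$ and $2\rho$ about a point of $V_k$, and let $q$ be $K_1$-bounded. Then the position, the residue modulo $q$, the integer part $b$ modulo $q$ (in $V_k\cap\Z^{mk^s}$) and the remainder $y$ (in $V_k$) are independent and uniform. The error is $R^{-\Omega(1)}$ on convex sets.
\end{lemma}
\begin{proof}
Some component of $\xi\cdot\Theta$ is $\xi'\cdot\widetilde B/s!$ with $\xi'\notin V^\perp$. So the first claim follows from Lemma \ref{lem.triv}(iii). For the second, smooth the test in $y$ by $\psi$ at scale $\rho R^{-1/4}$ and expand it as a Fourier series in $\Theta/q$. Frequencies beyond $R^{1/2}/\rho$ contribute a negligible amount, by the decay of $\widehat\psi$. So do the other frequencies outside $V_k^\perp$, by the first claim. What is left is Haar measure on the image of $V_k$ in the torus, which within the ball is Lebesgue measure on $V_k$.
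\end{proof}

Let $-1\leq j\leq s$ and let $(n_\omega)_{\omega\in\{0,1\}^{j+1}}$ be a cube in $Q$. Let $M$ be the matrix taking $\f$ to the base point and sides of the cube $(w_\f(n_\omega))$. We call the cube \textbf{$(q,E)$-good} if the $v$-part of $M$ has a right inverse $M'/q$ with $M'$ integral, and a right inverse $M^+$ with entries at most $E/L$.

Suppose that $D_0$ columns of the cube are random and $X$ is $K$-bounded. Then there is a $K$-bounded $E$ with
\begin{equation}\label{eq.good}
\mathbb P(\text{the cube is not $(q,E)$-good for any }q\leq X)\leq\exp(O(K^2))X^{-20}.
\end{equation}
To see this, take $30$ disjoint square minors. An integer $q\leq X^2$ divides a given one with probability at most $\exp(O(K^2))q^{-9/10}$. A prime $\varpi$ does so with probability $O(K/\min(\varpi,L))$, and the first minor has only $\poly(K)$ prime factors above $L$ unless it vanishes. This bounds their greatest common divisor. A determinant is also unlikely to be small compared with its maximum, which gives $M^+$.

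\begin{lemma}[Resampling]\label{lem.res}
There is a $K$-bounded integer $c_0$ with the following property. Let the cube be $(q,E)$-good, let $q'$ be a multiple of $c_0q^s$, let $q',E,\eta^{-1}$ be $K_1$-bounded, and let $|g_\omega|\leq1$. Replace $(w_\f(n_\omega))$ by a uniformly random cube with vertices in the same $q'$-cells of mesh $\eta$. This changes $\E_\f\prod_\omega g_\omega(w_\f(n_\omega))$ by at most $\eta E^s\exp(\poly(K))$.
\end{lemma}
\begin{proof}
Write $w_\f(n_\omega)=\ell_\omega M\f$. Expand the second factor $\Omega(\Theta(\f))$ of (\ref{eq.frame}) as a Fourier series, truncated at $R^{1/2}/\rho$. Call a frequency $\xi$ \emph{split} if, on $V_{t+D}$, it is a linear function of the arrays $(\ell_\omega M)^{\otimes s}y$. We first show that only split frequencies matter.

Suppose that the term $\xi$ is not negligible. By Cauchy--Schwarz in $s+1$ directions it is controlled by the $U^{s+1}$ norm of any one $g_\omega$. Apply Lemma \ref{lem.lss} to the dual function at each vertex in turn, and so replace each $g_\omega$ by a character. We find phases with
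\[
\xi\cdot\Theta(\f)+\sum_\omega P_\omega(\ell_\omega M\f)\sim0
\]
at complexity $\poly(K_2)$. Let $\Pi$ be the orthogonal projection onto the common kernel of the $(\ell_\omega M)^{\otimes s}$. It commutes with $S_s$, so by polarisation it is a rational combination $\sum\lambda_kM_k^{\otimes s}$ of $K_1$-bounded height. Apply that combination of substitutions. By Lemma \ref{lem.triv}(iv) the $P_\omega$ disappear, so $\xi\cdot\Pi\Theta\sim0$. By Lemma \ref{lem.eq}, $\xi\cdot\Pi$ vanishes on $V_{t+D}$, which says that $\xi$ is split.

We may therefore replace $\Omega$ by its average $\Omega'$ along $\Pi V_{t+D}$. Let $\Pi_0$ be the analogous projection for the $\ell_\omega$. Write $1-\Pi_0=\sum C_\omega\ell_\omega^{\otimes s}$, and let $c_0$ be a common denominator of the $C_\omega$. For split $\xi$ and $y\in V_{t+D}$ we have
\[
\xi\cdot y=q^{-s}\xi\cdot M'^{\otimes s}M^{\otimes s}y=q^{-s}\xi\cdot M'^{\otimes s}\sum_\omega C_\omega(\ell_\omega M)^{\otimes s}y.
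\]
So $\Omega'$ is a function of the cube.

Take two cubes with vertices in the same cells, and let $\Delta y_\omega$ be the differences of their remainders. The array $\sum C_\omega\Delta y_\omega$ is small and differs from an element of $V_{a(j+2)}$ by an integer array, so it lies in $V_{a(j+2)}$. By the last display, passing from one cube to the other has the same effect on $\Omega'$ as translating its argument by $(M^+)^{\otimes s}\sum C_\omega\Delta y_\omega$. This is an element of $V_{t+D}$ of size at most $\tau\eta E^s\exp(\poly(K))$.

Similarly, the difference of the two cubes is the image under $M$ of an integer vector of size at most $N\eta E\exp(\poly(K))$. So, by the Lipschitz bound for $\psi$, the density of the cube varies on each product of cells by at most $\eta E^s\exp(\poly(K))$ times a majorant. The majorant is obtained by quadrupling $N$ and $\tau$, and it has $K$-bounded mass by Lemma \ref{lem.eq}.
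\end{proof}

The next lemma is the reason our bounds do not depend on $\rho$. For $j<s$ it is a form of the densification argument of Conlon, Fox and Zhao \cite{CFZ}. For $j=s=2$ compare \cite{Pre}.

\begin{lemma}[Relative inverse theorem]\label{lem.rel}
On a box of dimension at most $K$ let $|g|\leq\nu\leq\exp(\poly(K_2))$, with $\|\nu-1\|_{U^s}$ negligible. Suppose that $\|g\|_{U^{j+1}}^{2^{j+1}}$ is at least $e^{-K}$ if $1\leq j<s$, or at least $e^{-K}\|\nu\|_\infty$ if $j=s$. Then $g$ has $K$-large correlation with a character of degree $j$ and complexity $\poly(K)$.
\end{lemma}
\begin{proof}
The case $s=1$ is Parseval's identity, so let $s\geq2$. Embed the box in a product of cyclic groups, extending $g$ by $0$ and $\nu$ by $1$. Replacing $\nu$ by $(\nu+1)/2$ we may assume $\nu\geq\frac12$. We suppress complex conjugates.

Let $\mathcal A$ consist of averages of products of $\poly(K_2)$ many $U^s$-dual functions of $K_2$-bounded functions. At $x=x_1+\dots+x_s$, a member of $\mathcal A$ is an average of products of functions each omitting some $x_i$ (cf.\ \cite{Zhao}). So multiplication by it preserves the property of having negligible $U^s$ norm.

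Fix a character $\chi$ of degree $s$ and complexity $\poly(K_2)$; take $\chi=1$ if $j<s$. Call a function \emph{pure} if it is an average of functions $a(x)\chi(x+h)$ with $a\in\mathcal A$. By Lemma \ref{lem.triv}(i), if $g'$ is pure then $|g'|^2$ has negligible correlation with $K_2$-bounded functions of negligible $U^s$ norm.

Consider an average over $(s+1)$-dimensional cubes in which some vertices carry $|g'|^2$ or $1$, and the rest carry $\nu$. A copy of $\nu$ next to a vertex of the first kind may be replaced by $1$: once that edge is fixed, the other vertices contribute a member of $\mathcal A$. Hence every copy may be replaced by $1$. Taking first and second moments in $h$ shows that
\[
\E_y|g'(y)|^2\prod_{\omega\in\{0,1\}^s\setminus0}\nu(y+\omega\cdot h)=\|g'\|_2^2
\]
up to an error negligible in $L^2(h)$, and likewise with $g'=1$. Also $\E_h\prod_{\omega\neq0}\nu(x+\omega\cdot h)$ is $1$ up to negligible error for every $x$. This follows by expanding in $\nu-1$ and applying Cauchy--Schwarz at a maximal vertex of each term.

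Now place a pure $g'$ at a vertex of the $(s+1)$-cube and functions bounded by $O(\nu)$ elsewhere. It follows that the dual function at a neighbour of $g'$ is pure and is pointwise $O(\|g'\|_2)$, up to negligible error.

Let $j=s$; we now choose $\chi$. Let $T$ be the self-adjoint operator taking $g'$ to this dual function, with $g$ at the remaining vertices. Since $\langle Tg,g\rangle=\|g\|_{U^{s+1}}^{2^{s+1}}$ and $\|g\|_2^2=O(\|\nu\|_\infty)$, the operator has a $K$-large eigenvalue $\lambda$. A unit eigenfunction is $K_2$-bounded and has $K_2$-large $U^{s+1}$ norm. By Lemma \ref{lem.lss} it has $K_2$-large correlation with a character, which we take as $\chi$.

The sequence $a_l=\|T^l\chi\|_2$ is log-convex, with $a_0\leq1$ and $a_l\geq\lambda^l\exp(-\poly(K_2))$. So $a_{l+1}/a_l\geq a_l/a_{l-1}\geq\lambda/2$ for some $l\leq\poly(K_2)$. Then $g_1=T^l\chi/a_{l-1}$ and $Tg_1$ are pure and $O(1)$. Placing them on an edge, with $g$ elsewhere, gives the $K$-large cube average $\|Tg_1\|_2^2$.

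For any $j$ we now densify. Let $\mathcal D$ be the dual function at a vertex still carrying $g$, chosen next to a vertex already replaced if $j=s$. Then $\mathcal D$ is pure and $O(1)$. Also $|\E g\mathcal D|^2\ll\E\nu|\mathcal D|^2$, which is $\|\mathcal D\|_2^2$ up to negligible error. So we may replace this copy of $g$ by $\mathcal D$. Stop when one copy is left.

With that vertex held fixed, the average is controlled by the $U^{j+1}$ norm at any other vertex. Since $\E|g|=O(1)$, the dual function at any other vertex is therefore $O(1)$ with $K$-large $U^{j+1}$ norm. By Lemma \ref{lem.lss} we may replace the other vertices one at a time by patches of complexity $\poly(K)$. Fix the sides of the cube, and expand the top slots in Fourier series.
\end{proof}

In the remaining lemmas some columns of $n$ may already have been fixed. The patches and averages then refer to the free columns.

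\begin{lemma}[Matching]\label{lem.match}
Let $1\leq j\leq s$ and write $n=(n',n'')$, where $n'$ has $D_0$ columns. Let $|g|\leq1$ and let $\mathcal W$ be a set of frames of probability at least $e^{-K}$. Suppose each $\f\in\mathcal W$ has a character $e_\f$ of degree $j$ and complexity $K$, with phase $P_\f$, such that $|\E_ng(z_\f(n))e_\f(n)|\geq e^{-K}$.

Then there is a phase $P(n'',w)$ of degree $j$ and complexity $\poly(K)$ with the following property. With $K$-large probability, $\f\in\mathcal W$ and $P_\f(n',\cdot)\sim P(\cdot,w_\f(n',\cdot))$ for every $n'$.
\end{lemma}
\begin{proof}
Rotate the $e_\f$ to make the correlations positive. Let $\Gamma(z)$ be the conditional expectation of $1_{\mathcal W}e_\f(n)$ given $z_\f(n)=z$. Then $\E1_{\mathcal W}e_\f\overline\Gamma=\E|\Gamma|^2\geq e^{-4K}$. By Lemma \ref{lem.triv}(i), $\E_\f\|\Gamma\circ z_\f\|_{U^{j+1}}^{2^{j+1}}$ is $K$-large. By (\ref{eq.good}) we can fix the $n'$ part of the cube so that the cube is good and the average stays $K$-large.

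Apply Lemma \ref{lem.res} with a mesh $\eta$ to be chosen. Cut the range of $n''$ into slices of modulus $q'$, so fine that moving the cube within them rarely changes the cells. The average is now, up to a small error, a mixture of averages over all cubes in a product of sets $Z_\omega$, each a slice times a cell. For a $K$-large proportion of these products the average is $K$-large, and some cube has all its vertices a $K$-large fraction of the mesh away from the faces. These bounds do not depend on $\eta$.

Let $\beta$ be the Haar measure of a ball of radius $\eta\rho_1/q'$ in the image of $V_a$. Put $u=2^{j+1}$ if $j<s$, and $u=2^{s+1}-1$ if $j=s$. The values of $\Theta/q'$ at the vertices of a cube are determined by $u$ of them. By pigeonhole in the torus of such values, and Lemma \ref{lem.eq}, the cubes in $\prod Z_\omega$ make up a $K$-large multiple of $\beta^u$ of those in the underlying slices.

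On its slice, each $1_{Z_\omega}$ is at most a $K$-bounded multiple of $\beta\nu_\omega$, where $\nu_\omega$ is a normalised bump in $\Theta/q'$. By Lemmas \ref{lem.lss} and \ref{lem.eq}, $\|\nu_\omega-1\|_{U^s}$ is negligible. The counts in the proof of Lemma \ref{lem.rel} then show that $\|1_{Z_\omega}\|_{U^{j+1}}^{2^{j+1}}$ is at most a $K$-bounded multiple of $\beta^u$. So by Gowers--Cauchy--Schwarz, Lemma \ref{lem.rel} applies to a $K$-large multiple of $\Gamma1_{Z_0}/\beta$. It gives a character $\chi$ with $|\E_{Z_0}\Gamma\overline\chi|$ $K$-large, again independently of $\eta$.

Now choose $\eta$ small enough, and use Lemma \ref{lem.res} with $j=-1$ to pass from the uniform measure on cells back to the law of $z_\f(n)$. For some $Z_0$, and the fixed $n'$ at the base vertex, $|\E1_{\mathcal W}e_\f\cdot(\overline\chi1_{Z_0})\circ z_\f|$ is $K$-large. Along $w_\f$ the array $b$ is an integer polynomial in $n$, while $w/LN$ and $y/\rho_1$ vary slowly. So $1_{Z_0}\circ z_\f$ is constant on almost all parts of a fine partition into slices. This proves the claim for one $n'$. Lemma \ref{lem.triv}(iv) gives it for all, since changing $n'$ is a translation.
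\end{proof}

It remains to treat degree $0$. Here there is an arithmetic obstacle: modulo a prime, the points $w_\f(n)$ occupy few residue classes. We first show that a patch notices only a few primes.

Fix a $K$-large mesh, a $K$-large mesh for $n$, and an exponent $\ell\leq\poly(K)$. For squarefree $q$ let $\overline g_q$ be the average of $g$ over products of a $q^\ell$-cell with a slice of $Q$ of modulus $q^\ell$.

\begin{lemma}\label{lem.few}
Let $g=\Psi\phi^+(P)$ on $Q\times H$, where $\Psi$ has degree $s-1$ and complexity $K$, and $P$ and $\phi^+$ are as in Proposition \ref{prop.ret}. Let $X$, $\eta_1^{-1}$ and the squarefree $q_*$ be $K$-bounded. Then $q_*$ has a $K$-bounded squarefree multiple $q_0$ such that $\E_{Q\times H^*}|\overline g_{q_0q}-\overline g_{q_0}|\leq\eta_1$ for all squarefree $q\leq X$ coprime to $q_0$.
\end{lemma}
\begin{proof}
While the claim fails, multiply by an offending $q_i$. We bound the number of steps by $\poly(K)$. At step $i$, $g$ has $K$-large correlation on $Q\times H^*$ with $U_ie(\alpha_i\cdot z+\alpha_i'\cdot b)$. Here $U_i$ is a $1$-bounded function of the previous cell and slice, and $(\alpha_i,\alpha_i')$ is a non-trivial character modulo $q_i^\ell$. The bound is uniform in $i$.

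Expand $\phi^+$ in $K$-bounded frequencies $\zeta$. Expand the normalised test in rational multiples $\xi\cdot\Theta$ as in Lemma \ref{lem.eq}; its coefficients are $O(1)$. By that lemma, for each $\zeta$ at most one $\xi$ modulo $V_a^\perp$ makes $\zeta\cdot P+\xi\cdot\Theta$ $\poly(K_2)$-trivial. The other terms are negligible. So, on the whole box,
\[
|\E\Psi e(\zeta_i\cdot P+\xi_i\cdot\Theta)U_i'e(\alpha_i\cdot z)|\text{ is $K$-large,}
\]
where $U_i'$ depends only on the rough position and the previous residues of $z$. Moreover $\xi_i$, as a character of the lattice in $V_a$, is $\alpha_i'$ plus a character to the previous modulus.

By (L), for all but $\poly(K)$ values of $i$ the vector $\zeta_i$ is a $K$-bounded combination of earlier ones. Then $\xi_i$ is the same combination, so $\alpha_i'=0$ and $\alpha_i\neq0$. It also follows that all the phases $\zeta_i\cdot P+\xi_i\cdot\Theta$ are $K$-bounded combinations of $\poly(K)$ fixed ones.

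By (\ref{eq.samp}) and Lemma \ref{lem.exp} there is therefore one partition of the box into a $K$-bounded number of parts with the following property. Together with the previous residues, it determines each such $\alpha_i\cdot z$ outside a very small set. But $\alpha_i\cdot z$ is almost uniform on a non-trivial group and almost independent of the previous residues. By the chain rule, each of these steps accounts for $\Omega(1)$ of the entropy of the partition, which is $\poly(K)$.
\end{proof}

The next proof conditions until a set is spread out, in the manner of \cite{KMR}.

\begin{lemma}\label{lem.zero}
Suppose that at least $2D_0$ columns are free. Let $g$ be as in Lemma \ref{lem.few}, let $0\leq g'\leq1$, and put $F=g'-\alpha g$. Suppose that $\E_nF(z_\f(n))\geq e^{-K}$ with probability at least $e^{-K}$. Then for some $n$ and some proper cell $C$, the mean of $g'-(1-K^{-1})\alpha g$ on $\{n\}\times C$ is $K$-large.
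\end{lemma}
\begin{proof}
Fix $D_0$ columns so that single points are good and the hypothesis holds with a $K$-large $\gamma$ in place of $e^{-K}$. Let $q_*$ be the product of the primes up to $\poly(K)$ and those dividing $c_0$ or the denominator just obtained. Choose, in order: a large $K$-bounded $X$; a large $\ell$; a fine mesh for cells; a finer one for $n$; a very small $\eta_1$; and $q_0$ from Lemma \ref{lem.few}. Below, $q$ is squarefree and coprime to $q_0$.

Let $\E_q$ average $w$ over $(q_0q)^\ell$-cells. Put $\Delta_q=\sum_{q'\mid q}\mu(q/q')\E_{q'}$ and $F'=F-\sum_{q\leq X}\Delta_qF$. Then $|F'|\leq2X^2$, and $\E_qF'$ is essentially $0$ for $q\leq X$ by Lemma \ref{lem.eq}. Lemma \ref{lem.res} with $j=0$, and (\ref{eq.good}), give $\E_\f|\E_nF'(z_\f(n))|^2\leq X^{-10}$.

Partition the frames by fine cells of modulus $q_0^\ell$, and $Q$ by its slices of that modulus. For almost all pairs of parts, $w_\f(n)$ stays in one proper cell. For almost all pairs, too, $\alpha g$ has mean $\overline v+O(\gamma/100)$ on every refinement of that cell and slice by a modulus $q^\ell$ with $q\leq X$, for some number $\overline v$. By averaging there is such a pair, and a set $\mathcal W$ of relative density at least $X^{-8/3}$ in the frame cell, such that
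\begin{equation}\label{eq.pos}
\sum_{q\leq X}\E_n\Delta_qF(z_\f(n))\geq\gamma/2\quad\text{for }\f\in\mathcal W.
\end{equation}
Here $n$ now ranges over the chosen slice. If the conclusion fails, then on this cell and slice
\begin{equation}\label{eq.neg}
-\overline v-\gamma/5\leq\overline F_{q_0q}\leq-\overline v/K+\gamma/5\quad\text{for all }q\leq X.
\end{equation}

For a prime $\varpi\nmid q_0$ let $\f_\varpi$ be the residue of $\f$, and of the integer part of $\Theta(\f)$, modulo $\varpi^\ell$. By Lemma \ref{lem.eq} we may treat those $\f_\varpi$ with $\varpi$ dividing a given $q\leq X^2$ as independent and uniform. Let $T_\varpi$ average a function of $(n,w,b)\bmod\varpi^\ell$ over $n$, given $\f_\varpi$.

Because of the fixed columns, $(w,b)$ is uniform modulo $\varpi^\ell$ for each $n$. Its values at $n$ and $n'$ are independent unless $n-n'$ has rank less than $a$ modulo $\varpi$, which has probability at most $\varpi^{-20}$. So $T_\varpi$ has $L^2$ norm at most $\varpi^{-10}$ on functions of mean zero. The $q$th term in (\ref{eq.pos}) is $\bigotimes_{\varpi\mid q}T_\varpi$ applied to the part of $\overline F_{q_0q}$ having mean zero at each $\varpi\mid q$.

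Choose $q_1\leq X^2$, and values of $\f_\varpi$ for $\varpi\mid q_1$, to maximise $q_1^{-4}$ times the conditional density of $\mathcal W$. Then $q_1\leq X^{2/3}$. Condition on these values and on $\mathcal W$. For $q_2\leq X$ coprime to $q_1$, the law of $(\f_\varpi)_{\varpi\mid q_2}$ then has density at most $q_2^4$, and so has $L^2$ norm at most $q_2^2$.

Average (\ref{eq.pos}), grouping the terms by the part $q_2$ of $q$ coprime to $q_1$. If $q_2\leq X/q_1$ then the sum over divisors of $q_1$ is complete and telescopes. By (\ref{eq.neg}), the group $q_2=1$ contributes at most $-\overline v/K+\gamma/5$. The other complete groups contribute at most $q_2^{-8}(\overline v+\gamma)$ each. Their total is at most $(\overline v+\gamma)/10K$, as $q_2$ has no small prime factor. The incomplete groups contribute at most $\sum_{q_2>X/q_1}q_1q_2^{-8}\leq1/X$. The sum is less than $\gamma/2$, a contradiction.
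\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.ret}]
Call an object \emph{local} if it depends on $\f$, and \emph{global} if it is defined on $Q\times H$. We make the local phases global one degree at a time, for $j=s,\dots,1$.

At stage $j$ we have a global function $F(z,\theta)$, Lipschitz in $\theta$. With $K$-large probability we have a local patch $\Psi_\f$ of degree $j-1$ and local phases $P_\f$ of degree $j$ for which the score $\E_n\Psi_\f F(z_\f,P_\f)$ is $K$-large. At first $F=f\phi^--\alpha\phi^+$.

Approximate $F$ uniformly by a Fej\'er sum $\sum F_\xi(z)e(\xi\cdot\theta)$. Call $\xi$ \emph{essential} for $\f$ if $|\E_n\Psi_\f F_\xi(z_\f)e(\xi\cdot P_\f)|$ exceeds a small $K$-large threshold. By (L) and pigeonhole we may assume that the essential frequencies of each frame generate the same group, with the same essential generators $\xi_1,\dots,\xi_l$. Let $\Gamma$ be its annihilator. Averaging $F$ over translates by $\Gamma$ removes only inessential terms, so the score stays $K$-large.

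For each $i$, apply Lemma \ref{lem.match} repeatedly to the frames not yet matched, until very few are left. This gives a $K$-bounded list of global phases. By pigeonhole there are global phases $\chi_i$ with $\xi_i\cdot P_\f\sim\chi_i\circ z_\f$ for all $i$ at once, with $K$-large probability. Fix $n'$ by averaging. Let $\Xi$ be the matrix with rows $\xi_i$, and put $P=\Xi^+\chi$, where $\Xi^+$ is the Moore--Penrose inverse. Since $\Xi\Xi^+\Xi=\Xi$, we have $\Xi(P_\f-P\circ z_\f)\sim0$.

Insert into the score a random patch $\Psi_1$ on the system of $P$. Insert also a random patch $\Psi_2$ of a local factor determining $\Xi(P_\f-P\circ z_\f)$, given by Lemma \ref{lem.triv}(ii). Both have degree $j-1$, and some choice keeps the score $K$-large. By (L), on their common support $P_\f-P\circ z_\f$ lies very close to a single coset of $\Gamma$, apart from a very small set. Undoing the average over $\Gamma$, we find a constant $\theta_0$ for which
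\[
\E_n\Psi_\f\Psi_2\cdot(\Psi_1F(\cdot,P+\theta_0))\circ z_\f\text{ is $K$-large.}
\]
Round $\theta_0$ and the constants in $\Psi_1$, and pigeonhole them. If $j>1$, write the local patch $\Psi_\f\Psi_2$ as a patch of degree $j-2$ times a bump in its top phases. Pigeonhole the widths, and absorb the bump into the new $F$. This completes the stage.

After $s$ stages only a local slice remains, which we round and pigeonhole. Lemma \ref{lem.zero} finishes the proof of the first claim.

For the second claim we choose $P$ differently at stage $s$. The components of the polynomials $\xi_i\cdot X\Theta_B$ are $\mathcal LB$, for a matrix $\mathcal L$ over the group ring $\Q[S_s]$. Its Moore--Penrose inverse is also over $\Q[S_s]$. Let $B^*=\mathcal L^+((\chi_i)_I)$, and let $P=X\Theta_{B^*}$, formed by substitution.

Substitutions commute with $z_\f$ up to translation. So Lemma \ref{lem.triv} gives $B^*\circ z_\f\sim\mathcal L^+\mathcal LB_\f$, and hence $\Xi(P_\f-P\circ z_\f)\sim0$ as before.

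Include in $\Psi_1$ the systems of the $\chi_i$ and all their substituted copies. On a set given by Lemma \ref{lem.flat}, the leading coefficients of each slot are the nearest integers to those of its polynomial $A_i$. By induction on weight, taking leading parts therefore commutes with the substitutions. So the degree $s$ part of $P$ is $X\Theta_{B'}$, where $B'$ is $\mathcal L^+$ applied to the components of the ordinary polynomials $\chi_i(x+nv)$.
\end{proof}

\section{The iteration theorem}\label{sec.it}

Let $C_s=30(s+2)^2$. A \textbf{game} of degree $s\geq0$ and complexity $K$ has dimensions $t$ and $D$ with $2C_st\leq D\leq K$, and a set of states. Each state $\sigma$ has a set $S_\sigma\subset G^t$ and a grade $g\in\{0,\dots,K\}$. Each grade has a threshold $\delta_g\in[e^{-K},1]$.

Each state also has at most $e^K$ \textbf{moves}. A move consists of a $2t\times t$ integer matrix $\Lambda$ and a positive integer $\lambda$, both of size at most $e^K$, together with a map $z\mapsto\sigma_z$ from $G^t$ to the states of some higher grade $g'$. We write $S'=\{(z,x):x\in S_{\sigma_z}\}$, and say that the move \textbf{freezes} $z$.

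A \textbf{window} is a map $n\mapsto y+nu$ on $W_N^t$, with $y\in G^t$, $u\in G^D$, $u_1\neq0$ and $N\geq e^K$. We require that whenever $S_\sigma$ has density at least $\delta_g$ on a window, there are a move and a patch $\Psi$ on $W_{\lambda N}^{2t}$ of degree $s$ and complexity $K$ with
\begin{equation}\label{eq.game}
\E_n\Psi(n)\big(1_{S'}(\Lambda y+nu)-10^4\delta_{g'}\big)\geq e^{-K}.
\end{equation}
Sets in fewer variables are padded with unused ones.

\begin{theorem}\label{thm.it}
If some state of a game has $S_\sigma=G^t$, then $p\leq\exp(\poly(K))$.
\end{theorem}
\begin{proof}
Suppose that $p$ is larger. If $s=0$, tile the slice in (\ref{eq.game}) by translates of $qW_{N'}^{2t}$ with $N'/N$ $K$-large, choose a tile, and fix $z$. This gives a dense window at a higher grade. Starting from a large enough $K$-bounded $N$ we can do this $K+1$ times, which is absurd.

For $s\geq1$ we build a game of degree $s-1$ and complexity $\poly(K)$. Let $k_*=(2K)^{2s+3}$ and $\kappa=1/k_*$. A \textbf{certificate} for $f:W_L^t\to[0,1]$, of level $\alpha$, radius $\rho$, rank $m$ and score $\gamma$, is a tuple $\theta$ of at most $k_*$ polynomials of degree at most $s$ such that
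\[
\E\big(f1_{\|\theta\|_\T\leq\rho}-\alpha1_{\|\theta\|_\T\leq(1+\kappa)\rho}\big)\geq\gamma.
\]
We require that the degree $s$ part of $\theta$ be $X\Theta_B$, where $X$ is a $0$--$1$ matrix and $B$ has $m$ coordinates. Radii are powers of $2$ not exceeding $1/8$.

Certificates arise by \textbf{refinement}. Suppose that $\phi^-\leq1$ and that $\phi^-(\theta)\leq\phi^+(\theta')$ whenever $\|\theta-\theta'\|_\T\leq3\rho$. Integrate the certificate expression for $\theta-c$, at level $\alpha/3$, against the weight $\sup_{\|\theta'-c\|_\T\leq\rho}\phi^-(\theta')$. The result is pointwise at least $(2\rho)^{\dim\theta}(f\phi^-(\theta)-\alpha\phi^+(\theta))$. So if the last bracket has mean $\gamma$, some $c$ gives a certificate of level $\alpha/3$ and score $\gamma\rho^{k_*}$. The same holds for means taken with a non-negative weight.

\emph{The new game.} Its states are the pairs $(\sigma,i)$ with $i\in\{1,2,3\}$, of grade $3g+i$, where $g$ is the grade of $\sigma$. The set of $(\sigma,i)$ consists of those $(y,v)\in G^{t+D_i}$ with $v_1\neq0$ for which $n\mapsto1_{S_\sigma}(y+nv)$, on $W_{L_i}^t$, has a certificate with
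\[
\text{level }10^{4-i}\delta_g,\qquad\text{rank}\leq gK^{s+1},\qquad\text{radius}\geq R^{-3s!k_*(3g+i)},\qquad\text{score }\gamma_i.
\]
For $i=3$ we further require that $\theta(n)=\Theta_B(o+n)-c$. Here $o$ lies in a larger lattice, and $B$ is $(\rho,R,M_0)$-regular at scale $L_3$, with $\rho$ the radius. The threshold for $(\sigma,i)$ is $\gamma_i/10^5$.

We take $D_1=C_st$, $D_3=C_s(2t+D_1)$ and $D_2=C_s(t+D_3)$. The new game has dimensions $t'=t+D_2$ and $D'=2C_st'$. The other parameters are $K$-bounded and are chosen in the order
\[
R,\quad\gamma_1^{-1},\quad\gamma_2^{-1},\quad\gamma_3^{-1},\quad L_1,\quad e^{K_2},\quad e^{M_0},\quad L_3,\quad L_2.
\]
The condition $R\geq\poly(K_2)$ holds if $R$ is large, since $K_2$ is polynomial in $\log R$. We add an initial state with full set. It moves, by a constant patch, to $(\sigma,1)$ where $S_\sigma=G^t$, using the empty certificate. (If $\delta_g>10^{-4}$, first replace it by $10^{-4}$ and delete the other states of that grade; no move can have led to them.) Frames with $v_1=0$ in $G$ always make up a negligible proportion, as $p$ and all sides are large, and we ignore them.

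Suppose the set of $(\sigma,i)$ is dense on a window of the new game. The points of that window are frames with $m=0$ and $d=D'$, and those in the set have $K$-large probability under (\ref{eq.frame}). So Proposition \ref{prop.ret} is available, with $f(n,w)$ the value of an indicator function at the corresponding point of a power of $G$. Fixing $n$ in its conclusion supplies the matrix of a move.

In particular, to get from type $i$ to type $i'$ it suffices to do the following. For each frame in the set, find a patch of degree $s-1$ in the coordinates of that frame, on which the next set has density at least $\gamma_{i'}/2$. The complexity of the patch, and the logarithm of its mean, must be bounded independently of $L_i$. Proposition \ref{prop.ret} with $k=0$ then gives (\ref{eq.game}). We call this a \emph{local move}.

\emph{From $(\sigma,1)$ to $(\sigma,2)$: lengthening.} Pigeonhole $X$ and $\rho$. Choose a Lipschitz $\phi^-$ between the indicators of the balls of radii $\rho$ and $(1+\kappa/4)\rho$. Choose $\phi^+$ between those of radii $(1+3\kappa/4)\rho$ and $(1+\kappa)\rho$. Apply Proposition \ref{prop.ret}, including its last assertion, and then Lemma \ref{lem.flat} with $D_2$ and $L_2$. Refine on each resulting frame. The rank is unchanged, the radius falls by a factor $O(k_*)$, and the level by a factor at most $10$. The score, and the proportion of frames, do not depend on $L_1$ or $L_2$. This defines $\gamma_2$.

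\emph{From $(\sigma,2)$ to $(\sigma,3)$: regularising.} We make a local move. Let $M_1=\poly(K,\log L_3)$ be large. Start with $V$ the whole space, $U=W_{L_2}$, and $\rho'=\rho/R$.

Suppose some integral $\xi\notin V^\perp$ with $|\xi|_1\leq R/\rho'$ makes $\xi\cdot\widetilde B$ $M_1$-trivial on $U^s$. Cut $V$ down by $\xi$ and its permutations, project $\widetilde B$ orthogonally onto the new $V$, and divide $\rho'$ by $R^2$. The projection commutes with $S_s$, so it defines a new $B$. By Lemma \ref{lem.triv}(v), the change in $B$ is a form with bounded denominators plus a form with small coefficients. Replace $U$ by a centred slice $qW_{N'}$, rescaled as a box. We choose it so that the change in $\Theta_B$ is almost constant modulo $1$ on each translate of $U^t$ in $W_{L_2}^t$.

Each such step adds $\poly(M_1)$ to the complexity of the slice. Here it suffices to shrink further in proportion to the accumulated cost just once, at the end; to allow for that shrinking we proceed as follows. At each step we shrink only enough to make the change almost constant on $U^t$ itself, and we transfer the terms of degree less than $s$ that appear on a translate to the lower order part of $\theta$. Equivalently, on the translate $o+U^t$ we write
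\[
\theta(o+n)=X\Theta_B(o+n)+\theta_{\rm low}(n)+(\text{an almost constant term})\pmod1,
\]
with $B$ the final form and $\theta_{\rm low}$ of degree less than $s$. No final shrinking is then needed. There are at most $s!m$ steps, and at the end $B$ is $(\rho',R,M_1)$-regular on $U$.

Choose a translate on which the score is at least $\gamma_2/2$. Insert a patch of degree $s-1$ on which $\theta_{\rm low}$ varies by at most $\kappa\rho/10$. Refine to radius $\rho'$ in the tuple $\Theta_B$, and apply Lemma \ref{lem.flat} within the translate, with $D_3$ and $L_3$. We get a patch $\Psi^*$ of frames, a proportion $\gamma_3$ of which have a certificate of the required form, apart from regularity. Here $\gamma_3$ depends on neither $M_1$ nor $L_3$, and the complexity of $\Psi^*$ within the translate does not depend on $M_1$.

If regularity fails for a frame $v$, then Lemma \ref{lem.triv}(v) gives
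\[
\|q\xi\cdot\widetilde B(v_1,\dots,v_s)\|_\T\leq\exp(\poly(M_0))/L_3
\]
for one of $\exp(\poly(M_0))$ pairs $(q,\xi)$ with $\xi\notin V^\perp$. By the choice of $M_1$, the first $L_3$ multiples of each such phase have bias at most $L_3^{-2}$ under $\Psi^*$. By the Erd\H os--Tur\'an inequality the bad frames have proportion at most $\exp(\poly(M_0))/L_3<\gamma_3/2$. This is the local move.

\emph{From $(\sigma,3)$ to $(\sigma_z,1)$: playing the old game.} Again we make a local move. Let $N_0$ be $K$-bounded and large. Let $\tau/\rho$ be $K$-large, and so small that $\rho_1\leq\kappa\rho/4$ for all $L\leq e^KN_0$. Neither choice depends on $R$. Let $N=\lfloor L_3e^{-K_2}\rfloor$.

Weight frames by (\ref{eq.frame}), with the centre uniform in the window and $c$ Haar-uniform in the image of $V_t$. For each $n$ the point $x+nv$ is uniform, up to an error much smaller than $\gamma_3$. Indeed, once $c$ is integrated out, the weight involves only entries of $\Theta(\f)$ that vanish when $v=0$. So its only split frequency is the trivial one, and the first step in the proof of Lemma \ref{lem.res} applies.

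Restrict $c$ to lie within $(1+\kappa/2)\rho$ of the centre of the certificate. This event contains the event that $x+nv$ satisfies the inner condition of the certificate, and is contained in the event that it satisfies the outer one. So, for some centre and some $c$, the expected density of $S_\sigma$ on $x+W_{N_0}^tv$ is at least $10\delta_g$. Hence (\ref{eq.game}) applies with probability at least $\delta_g$.

Write each patch obtained as a patch of degree $s-1$ times a bump $\phi$ in at most $K$ phases. Pigeonhole the move and, after rounding, the bump. Apply Proposition \ref{prop.ret} with $a=2t$, $L=\lambda N_0$ and our regular $B$. We get a proper $q$-cell $C$ on which $\Psi\phi(P)(1_{S'}-5000\delta_{g'})$ has $K$-large mean, with bounds independent of $R$ and $\rho$.

Absorb the slice of $C$ into $\Psi$. As functions of $(\Theta/q,P)$ put $\phi^-=\phi1_C$ and $\phi^+=(\phi+\epsilon)1_{C'}$, where $C'$ is $C$ enlarged by $3\rho''$. Since $C$ is proper, Lemma \ref{lem.eq} shows that $\epsilon$ and $\rho''/\rho$ may be taken $K$-large, independently of $R$, while keeping half the mean and meeting the hypothesis of refinement. In particular $\rho''\geq\rho/R$.

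The cell has density at least $(\rho/R)^{\poly(K)}$ in $H$. Apply Lemma \ref{lem.flat} with $D_1$ and $L_1$, moving only the blocks that are not frozen, and refine. The entries of $\Theta/q$ have degree $s$ parts given by $B/q$, or zero. Each of the at most $K$ new polynomials adds $t^s$ components. So we get certificates for $S_{\sigma_z}$ of rank at most $m+K^{s+1}$ and level $10^3\delta_{g'}$. Their score and proportion depend only on $K$ and $R$, and this defines $\gamma_1$. This is a local move which freezes $z$.

The new game has degree $s-1$ and complexity $\poly(K)$, so the result follows by induction.
\end{proof}

\section{Proof of Proposition \ref{prop.reg}}\label{sec.reg}

Lemma \ref{lem.lss} alone gives increments of quasipolynomial size. To get polynomial ones we remove one direction of the cube at a time, using almost-periodicity. Working with large averages of non-negative functions, rather than with balanced functions, follows Kelley and Meka \cite{KM}.

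\begin{proof}[Proof of Proposition \ref{prop.reg}]
Suppose the conclusion fails. We define a game of degree $k$. Its states are triples $(P,i,\beta)$ with $0\leq i\leq k$. For $h\in(G^t)^i$ write $g_h(x)=\prod_{\omega\in\{0,1\}^i}f(P+x+\omega\cdot h)$. The set of the state is
\[
\{(x,h,v):\E_{n\in W_{L_i}^t}g_h(x+nv)\geq\beta^{2^i}\},
\]
where $v$ has $O(t)$ coordinates, enough for Proposition \ref{prop.ret}.

We start at $(P_0,0,0)$, whose set is full. A state with $i\geq1$ moves to $(P,i-1,\beta-\epsilon/4k)$. A state with $i=0$ moves to states $(P',k,\beta+\epsilon/2)$. Each cycle gains $\epsilon/4$, so the sets are empty after at most $5/\epsilon$ cycles; we keep only the states reached by then. Thresholds depend only on $i$. We choose the $K$-bounded parameters in the order $\delta_k^{-1},L_k,\dots,\delta_0^{-1},L_0$. Let $\epsilon'=(\epsilon/2)^{O_k(1)}$ be small.

Suppose a set is dense on a window. Apply Proposition \ref{prop.ret}, with $s=1$, $m=0$ and no phases, to each popular $h$. Tile the resulting slices and pigeonhole. We find a window $Y$, whose side has $K$-large ratio to the original, such that
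\[
\E_{x\in Y}g_h(x)\geq\beta^{2^i}-\epsilon'
\]
for a $K$-large proportion of $h$. Its base point is a $K$-bounded combination of the old ones plus a lattice translate, and its generators are $K$-bounded multiples of the old ones.

\emph{The case $i=0$.} Let $N$ be a small $K$-large fraction of the side of $Y$. For a proportion at least $\epsilon/8$ of $z_1\in Y$, the mean of $f$ on the window of side $N$ at $P+z_1$ is at least $\beta-\epsilon/4$. The conclusion of the proposition fails at each such point. So for some $j$, with probability at least $\epsilon^2/8J$, the point $P'=\Phi_j(P+z_1,z)$ has $\|f(P'+\cdot)\|\geq\beta+3\epsilon/4$.

Freeze $(z_1,z)$. Take the slice on which $x$ has side $N$, $h$ has side $2N/\kappa$, and $v$ is very short. The differences $x_l^1-x_l^0$ have density at most $\exp(O(Dt))$ there. So by averaging the next set has $K$-large density on this slice, with a bound independent of the $L_i$. This defines $\delta_k$.

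\emph{The case $i\geq1$.} Write $h=(h',h_i)$ and $\beta'=(\beta-\epsilon/4k)^{2^{i-1}}$. Restrict $h_i$ to a popular window with the same generators as $Y$, so small that adding it to $Y$ at most doubles $Y$. For each popular $h'$ the function
\[
F(h_i)=\E_{x\in Y}g_{h'}(x)g_{h'}(x+h_i)
\]
has Fourier $\ell^1$ norm $O(1)$ in the lattice coordinates. For a suitable $r=\poly(K)$ its $L^r$ norm is at least $\beta^{2^i}-2\epsilon'$.

Sample Fourier coefficients and use the Marcinkiewicz--Zygmund inequality, as in \cite{CLS}. This approximates $F$ to within $\epsilon'$ in $L^r$ by a trigonometric polynomial with $\poly(K)$ frequencies $\theta$. Let $\mu$ be the probability measure proportional to $\psi(\theta x/\epsilon')$, reduced modulo $1$, on a still smaller centred box. Then $F*\mu*\mu$ is within $O(\epsilon')$ of $F$ in $L^r$. So for some $h_i$,
\[
\E_{x\in Y}(g_{h'}*\mu)(x)(g_{h'}*\mu)(x+h_i)\geq\beta^{2^i}-O(\epsilon').
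\]
Hence $g_{h'}*\mu\geq\beta'+\epsilon'$ somewhere. After pigeonholing the location there is a box on which
\[
\E_x(g_{h'}(x)-\beta')\phi_{h'}(\theta_{h'}x)
\]
is $K$-large, for a $K$-large proportion of $h'$, where $\phi_{h'}$ is a translate of our bump.

It remains to make the frequencies depend on $h'$ in a structured way. As in the proof of Proposition \ref{prop.ret}, average $\phi_{h'}$ over the annihilator of its essential frequencies. It becomes a Lipschitz function of $\poly(K)$ linear phases $e(\lambda(h')x)$, each having $K$-large correlation with $g_{h'}$ or with $1$.

Consider one such family $\lambda$, of the first kind, on a $K$-large set of $h'$. For some $|b|\leq1$ the average
\[
\E_{h',x}b(h')e(\lambda(h')x)\prod_\omega f(P+x+\omega\cdot h')
\]
is $K$-large. It is controlled by the $U^{i+1}$ norm of each factor. Applying Lemma \ref{lem.lss} to the dual functions, we replace the factors by patches of degree $i$. So for a $K$-large set of $h'$, the phase $e(\lambda(h')x)$ correlates in $x$ with one patch $\Psi_0(x,h')$. Repeat on the remaining $h'$ and pigeonhole. We get such a patch for every family at once, taking $\Psi_0=1$ for the second kind.

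Apply (\ref{eq.samp}) in $x$, with the same shifts for all $h'$. We find a factor of degree $i$ in $(x,h')$ that determines all the $e(\lambda(h')x)$ once $h'$ is given. Hence for one of its patches $\Psi$, and some $b$ with values in $[0,1]$, the mean of $\Psi(x,h')b(h')(g_{h'}(x)-\beta')$ is $K$-large.

Apply Lemma \ref{lem.flat} with side $L_{i-1}$, moving only $x$. It gives a patch on which the next set has $K$-large density, with a bound independent of $L_{i-1}$. This defines $\delta_{i-1}$.

We have a game of complexity $\poly(K)$ with a full state. Theorem \ref{thm.it} now contradicts the hypothesis on $p$.
\end{proof}

\begin{thebibliography}{KMR17}
\bibitem[BV10]{BV} A.~Bogdanov and E.~Viola. Pseudorandom bits for polynomials. \emph{SIAM J. Comput.} 39 (2010).
\bibitem[CP20]{CP} J.~Chapman and S.~Prendiville. On the Ramsey number of the Brauer configuration. \emph{Bull. Lond. Math. Soc.} 52 (2020).
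\bibitem[CFZ15]{CFZ} D.~Conlon, J.~Fox and Y.~Zhao. A relative Szemer\'edi theorem. \emph{Geom. Funct. Anal.} 25 (2015).
\bibitem[C\L S13]{CLS} E.~Croot, I.~\L aba and O.~Sisask. Arithmetic progressions in sumsets and $L^p$-almost-periodicity. \emph{Combin. Probab. Comput.} 22 (2013).
\bibitem[CS17]{CS} K.~Cwalina and T.~Schoen. Tight bounds on additive Ramsey-type numbers. \emph{J. Lond. Math. Soc.} 96 (2017).
\bibitem[Deu73]{Deu} W.~Deuber. Partitionen und lineare Gleichungssysteme. \emph{Math. Z.} 133 (1973).
\bibitem[FK06]{FK} J.~Fox and D.~J.~Kleitman. On Rado's boundedness conjecture. \emph{J. Combin. Theory Ser. A} 113 (2006).
\bibitem[Hat09]{Hat} H.~Hatami. On generalizations of Gowers norms and their geometry. Preprint, 2009.
\bibitem[KL08]{KL} T.~Kaufman and S.~Lovett. Worst case to average case reductions for polynomials. \emph{FOCS}, 2008.
\bibitem[KM23]{KM} Z.~Kelley and R.~Meka. Strong bounds for 3-progressions. \emph{FOCS}, 2023.
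\bibitem[KMR17]{KMR} P.~Kothari, R.~Meka and P.~Raghavendra. Approximating rectangles by juntas and weakly-exponential lower bounds for LP relaxations of CSPs. \emph{STOC}, 2017.
\bibitem[LSS24a]{LSS} J.~Leng, A.~Sah and M.~Sawhney. Quasipolynomial bounds on the inverse theorem for the Gowers $U^{s+1}[N]$-norm. arXiv:2402.17994.
\bibitem[LSS24b]{LSS2} J.~Leng, A.~Sah and M.~Sawhney. Improved bounds for Szemer\'edi's theorem. arXiv:2402.17995.
\bibitem[Ope26]{OAI} OpenAI. Quasipolynomial bounds for arithmetic progressions. Preprint, 23 September 2026, github.com/openai/math.
\bibitem[Pre24]{Pre} S.~Prendiville. An inverse theorem for the Gowers $U^3$-norm relative to quadratic level sets. Preprint, 2024.
\bibitem[Rad33]{Rad} R.~Rado. Studien zur Kombinatorik. \emph{Math. Z.} 36 (1933).
\bibitem[San26a]{San1} T.~Sanders. On Rado's single equation theorem. arXiv:2603.18179.
\bibitem[San26b]{San2} T.~Sanders. Modular Schur numbers. arXiv:2604.23738.
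\bibitem[Sch77]{Sch} W.~M.~Schmidt. \emph{Small fractional parts of polynomials}. CBMS Regional Conference Series 32, 1977.
\bibitem[Sch16]{Schur} I.~Schur. \"Uber die Kongruenz $x^m+y^m\equiv z^m\pmod p$. \emph{Jahresber. Dtsch. Math.-Ver.} 25 (1916).
\bibitem[Tay81]{Tay} A.~D.~Taylor. Bounds for the disjoint unions theorem. \emph{J. Combin. Theory Ser. A} 30 (1981).
\bibitem[Zha14]{Zhao} Y.~Zhao. An arithmetic transference proof of a relative Szemer\'edi theorem. \emph{Math. Proc. Cambridge Philos. Soc.} 156 (2014).
\end{thebibliography}
\end{document}
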